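\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathrm{D}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Span}{\mathrm{Span}}

\begin{document}
\title{Projective structures with metric jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many derivatives of a projective structure are needed to decide whether it includes a Levi-Civita connection. In every dimension $n\geq 3$, and in every signature, the answer is exactly $n$. At each point of an open dense set, the structure is locally metrisable if and only if its $n$-jet is the jet of a metrisable structure. No assumption on the Weyl tensor is made. Explicit examples show that $n$ cannot be replaced by $n-1$, and that the dense set cannot be replaced by the whole manifold. We also prove that for $n\geq 5$ and a generic Weyl tensor, the first of Nurowski's necessary conditions, which is purely algebraic, is already sufficient.
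\end{abstract}

\maketitle
\tableofcontents

\section{Projective structures and their jets}

\subsection{Metrisability to a given order}
Let $M$ be a smooth manifold of dimension $n\geq 3$. A \emph{projective structure} $[\nabla]$ on $M$ consists of all the torsionless connections
\[
\hat\nabla_XY=\nabla_XY+A(X)Y+A(Y)X
\]
obtained from one of them by varying the 1-form $A$. It is \emph{metrisable near} $x$ if, on a neighbourhood of $x$, it contains the Levi-Civita connection of a metric of some signature. In a chart, the class has exactly one representative whose coefficients $\Pi^a_{~bc}$ are traceless. By the \emph{$k$-jet} of $[\nabla]$ we mean the $k$-jet of these coefficients.

\begin{definition}
The structure $[\nabla]$ is \emph{$k$-metrisable at} $x$ if there is a metric near $x$ whose projective structure has the same $k$-jet at $x$ as $[\nabla]$.
\end{definition}

This says that $[\nabla]$ passes, at $x$, every possible metrisability test of order at most $k$. We are concerned with the following question:

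\smallskip
`For which $k$ does $k$-metrisability force a projective structure to be metrisable?'
\smallskip

Liouville, Sinjukov and Mike\v s \cite{liu,sin,mik} reduced metrisability to a linear system. Its prolongation is a connection on a bundle of rank $\frac12(n+1)(n+2)$, see \cite{ema}. One then differentiates the curvature of this connection until the common kernel stops shrinking. For surfaces this was carried out by Bryant, Dunajski and Eastwood \cite{bde}, who showed that order $8$ suffices. For $n\geq3$ the same argument gives an order of about $n^2/2$, and we know of no better general bound.

Nurowski \cite{nur} wrote down necessary conditions of orders one, two and three for all $n\geq3$, and showed by an example that they are not sufficient. Dunajski and Eastwood \cite{de} studied the first order obstructions for $n=3$. Complete solutions were obtained under genericity assumptions by Eastwood \cite{ea} for $n=3$, and by Matveev \cite{mat} for $n=4$. The case in which the conformal class is given in advance is treated in \cite{mt}.

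We prove that the answer is $k=n$ (Theorem \ref{main}), and that this is the best possible (Propositions \ref{sharp} and \ref{dense}). The linear bound comes from following the \emph{vectors} $\sigma^{ab}\xi_b$, for a single generic covector $\xi$, in place of the candidate inverse metrics $\sigma^{ab}$ themselves. We also show that for $n\geq5$ the answer is generically $k=1$ (Theorem \ref{generic}).

\subsection{Curvature and notation}
All our considerations are local. We use a \emph{special} representative $\nabla$, that is, one which preserves a volume form. The representative with coefficients $\Pi^a_{~bc}$ is an example. Its curvature is
\begin{equation}\label{curv}
R(X,Y)Z=W(X,Y)Z+\mathsf P(Y,Z)X-\mathsf P(X,Z)Y,
\end{equation}
where the \emph{Weyl tensor} $W$ is totally traceless and depends only on $[\nabla]$. If $W$ vanishes on an open set, then the structure is locally flat there.

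We write $T$ for the tangent bundle, $(\theta^a)$ for a coframe, $\Omega$ for the curvature 2-form and $\D$ for the covariant exterior differential. A tensor $\sigma\in S^2T$ is regarded both as a bilinear form on $T^*$ and as a map $\xi\mapsto\sigma\xi$ from $T^*$ to $T$. We put $X\odot Y=X\otimes Y+Y\otimes X$, and for a $T$-valued form $\chi$ we put
\[
(\theta\odot\chi)^{ab}=\theta^a\wedge\chi^b+\theta^b\wedge\chi^a .
\]
Thus $(\theta\odot\mu)(X)=X\odot\mu$ for a vector $\mu$, and $(\theta\odot\nu)(X,Y)=X\odot\nu Y-Y\odot\nu X$ for an endomorphism $\nu$. Since there is no torsion,
\begin{equation}\label{ricci}
\D(\theta\odot\chi)=-\theta\odot\D\chi,\qquad \D^2\psi=\Omega\cdot\psi .
\end{equation}
Exactness of the Koszul complex gives, for an $S^2T$-valued $k$-form $\psi$ with $0<k<n$,
\begin{equation}\label{koszul}
\psi=\theta\odot\chi\ \text{ for some }\chi
\quad\Longleftrightarrow\quad
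\xi\wedge\psi(\xi,\xi)=0\ \text{ for all }\xi\in T^*.
\end{equation}
The right hand side says that the $k$-form $\psi(\xi,\xi)$ vanishes on $\ker\xi$.

Once a point $x$ is fixed, congruence $\bmod\ \mm^j$ means equality of all derivatives of order less than $j$ at $x$.

\subsection{The metrisability equation}
We use the following classical result, see \cite{ema} and \cite[Theorem 2.7]{nur}.

\begin{theorem}\label{liouville}
Let $\nabla$ be special, and take determinants with respect to a parallel volume form. The formula $\hat g=|\det\sigma|^{-1}\sigma^{-1}$ is a bijection between the nondegenerate sections $\sigma$ of $S^2T$ for which
\begin{equation}\label{met}
\D\sigma=\theta\odot\mu\quad\text{with some vector field }\mu,
\end{equation}
and the metrics $\hat g$ whose Levi-Civita connection lies in $[\nabla]$.
\end{theorem}

Let $\cS(x)\subset S^2T_x$ be the space of values at $x$ of the solutions of \eqref{met} defined near $x$. Let $\cJ_k(x)\supset\cS(x)$ be the space of values at $x$ of the sections $\sigma$ for which
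\begin{equation}\label{metk}
\D\sigma\equiv\theta\odot\mu \mod \mm^{k+1}
\end{equation}
with some $\mu$. It is found from the $k$-jet of $\nabla$ by linear algebra. A change of the special connection, $A=\der\phi$, is compensated by $\sigma\mapsto e^{-2\phi}\sigma$, so both spaces depend only on $[\nabla]$.

\begin{lemma}\label{jets}
The structure is $k$-metrisable at $x$, by a metric of a given signature, if and only if $\cJ_k(x)$ contains a nondegenerate tensor of that signature.
\end{lemma}

\begin{proof}
Work in a chart, with the traceless representatives and the coordinate volume form. Every metric is $\hat g=|\det\sigma|^{-1}\sigma^{-1}$ for a unique nondegenerate $\sigma$. Let $\Pi'$ be the coefficients of its projective structure, and put $C=\Pi-\Pi'$. Since $\sigma$ solves \eqref{met} for $\Pi'$, we have $\D\sigma=C\cdot\sigma$ modulo $\theta\odot T$.

It therefore suffices to show that the bundle map $C\mapsto C\cdot\sigma \bmod \theta\odot T$ is injective on traceless $C$. Lower the indices with $g=\sigma^{-1}$. The equation $C\cdot\sigma=\theta\odot\mu$ reads $C_{abc}+C_{bac}=g_{ac}\mu_b+g_{bc}\mu_a$. Its only solution symmetric in $bc$ is $C_{abc}=\mu_ag_{bc}$, and this is traceless only when $\mu=0$.
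\end{proof}

\section{When is a metric jet the jet of a metric structure?}\label{sec2}

This section is devoted to the proof of our main result. The regular points mentioned in it are specified in Definition \ref{regular}. They form an open dense subset of $M$.

\begin{theorem}\label{main}
Let $[\nabla]$ be a smooth projective structure in dimension $n\geq3$, and let $x$ be a regular point. Then $[\nabla]$ is metrisable near $x$, by a metric of a given signature, if and only if it is $n$-metrisable at $x$ by a metric of that signature. In this case $\cS(x)=\cJ_n(x)$.
\end{theorem}

\subsection{A filtration of the candidates}
Let $K_1\subset S^2T$ consist of the tensors $\sigma$ such that
\begin{equation}\label{first}
\xi\big(W(X,Y)\,\sigma\xi\big)=0\qquad\text{for all }\xi\in T^*\text{ and all }X,Y\in\ker\xi .
\end{equation}
By \eqref{curv} we may replace $W$ by $R$ here. So by \eqref{koszul} the condition means that
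\begin{equation}\label{first2}
\Omega\cdot\sigma=\theta\odot\nu\quad\text{for some }\nu .
\end{equation}
This is the algebraic condition of \cite[Proposition 2.11]{nur}, from which the determinantal obstructions of \cite[Theorem 2.13]{nur} are derived.

On an open set where $K_m$ is a subbundle, define
\begin{equation}\label{Km}
K_{m+1}=\{\sigma\in K_m:\ \D\sigma\in T^*\otimes K_m+\theta\odot T\}.
\end{equation}
Here $\sigma$ is extended to a section of $K_m$, and the condition does not depend on the extension. We also define the integers
\[
d_m=\max_{\xi\in T^*}\ \dim K_m\xi,\qquad K_m\xi=\{\sigma\xi:\sigma\in K_m\}\subset T .
\]
In each fibre the maximum is attained on a Zariski open set of covectors $\xi$.

\begin{lemma}\label{basic}
At a point where $W\neq0$ we have $d_1\leq n-1$ and $(T^*\otimes K_1)\cap(\theta\odot T)=0$.
\end{lemma}

\begin{proof}
If $d_1=n$, then \eqref{first} gives $\xi\wedge\xi(W(\cdot,\cdot)Z)=0$ for all $Z$ and generic $\xi$, hence for all $\xi$. By exactness of the Koszul complex, $W(X,Y)Z=p(Y,Z)X-p(X,Z)Y$ for some tensor $p$. Since $W$ is traceless, $p=0$, which is a contradiction.

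Suppose that $X\odot\mu\in K_1$ for all $X$, with $\mu\neq0$. If $\xi(\mu)\neq0$, the vectors $(X\odot\mu)\xi=\xi(\mu)X+\xi(X)\mu$ fill $T$. This contradicts $d_1<n$.
\end{proof}

Suppose that $W\neq0$ and $K_{m+1}=K_m=K$ on an open set. By Lemma \ref{basic} there is a unique bundle map $\mu:K\to T$ such that
\begin{equation}\label{tilde}
\tilde\nabla_X\sigma=\nabla_X\sigma-X\odot\mu(\sigma)
\end{equation}
is a connection on $K$. Its parallel sections solve \eqref{met}. We denote its curvature by $\tilde R$, and regard it as a bundle map $K\to\Lambda^2T^*\otimes K$.

\begin{definition}\label{regular}
A point $x$ is \emph{regular} if either $W$ vanishes near $x$, or $W(x)\neq0$ and the following integers are constant near $x$: the numbers $\dim K_m$ and $d_m$ for $1\leq m\leq n$ and, in case $K_1=K_2$, the rank of $\tilde R$.
\end{definition}

Each of these finitely many functions is defined where the preceding ones are locally constant, and is bounded and semicontinuous there. Hence the regular points form an open dense set.

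In the rest of this section $x$ is a regular point with $W(x)\neq0$.

\begin{lemma}\label{approx}
Let $1\leq m\leq k\leq n$, and let $\sigma$ satisfy \eqref{metk}. Then there is a section $\sigma_m$ of $K_m$ with $\sigma\equiv\sigma_m \bmod \mm^{k-m+1}$. In particular, $\cJ_k(x)\subset K_k(x)$.
\end{lemma}

\begin{proof}
If a bundle map of constant rank sends a section to zero mod $\mm^j$, then this section is congruent mod $\mm^j$ to a section of the kernel. Applying $\D$ to \eqref{metk} gives $\Omega\cdot\sigma\equiv-\theta\odot\D\mu \bmod\mm^k$, which proves the case $m=1$.

Given $\sigma_m$ with $m<k$, we have $\D\sigma_m\equiv\theta\odot\mu\bmod\mm^{k-m}$. We apply the same observation to the bundle map
\[
K_m\longrightarrow (T^*\otimes S^2T)\big/\big((T^*\otimes K_m)\oplus(\theta\odot T)\big)
\]
induced by $\D$, whose kernel is $K_{m+1}$.
\end{proof}

\subsection{Testing on a single covector}
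We borrow a term from operator theory, cf.\ \cite{lar}. A subspace $K\subset S^2T_y$ will be called \emph{reflexive} if it contains every $\sigma\in S^2T_y$ such that $\sigma\xi\in K\xi$ for all $\xi$ in some nonempty open set. The next proposition is the key step.

\begin{proposition}\label{reflexive}
Let $k\leq n$, and suppose that $K_k(x)$ contains a nondegenerate tensor. Then $K_1,\dots,K_k$ are reflexive at all points near $x$. Consequently, if $m<k$ and $d_{m+1}=d_m$, then $K_{m+1}=K_m$ near $x$.
\end{proposition}

\begin{proof}
Fix $y$ near $x$, so that $K_k(y)$ contains a nondegenerate tensor $\sigma_0$. The space $K_1$ is reflexive, because \eqref{first} is a polynomial identity in $\xi$ which involves $\sigma$ only through $\sigma\xi$.

Suppose that $K_m$ is reflexive, with $m<k$. If $\dim K_m=1$, then $K_{m+1}=K_m$ and there is nothing to prove. So let $\dim K_m\geq2$, and let $\sigma\in S^2T_y$ satisfy $\sigma\xi\in K_{m+1}\xi$ on an open set of covectors. Then $\sigma\in K_m$, and we extend $\sigma$ to a section of $K_m$.

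Choose sections $\tau_1,\dots,\tau_d$ of $K_{m+1}$ such that the vectors $\tau_i\xi$ form a basis of $K_{m+1}\xi$ for generic $\xi\in T_y^*$. There are vectors $\mu_i$, and rational functions $f_i$ on $T^*_y$, homogeneous of degree zero, such that at $y$
\[
\nabla_X\tau_i-X\odot\mu_i\in K_m,\qquad \sigma\xi=\sum_i f_i(\xi)\,\tau_i\xi .
\]
Define a rational function, homogeneous of degree one, by
\[
c(\xi)=\sum_i f_i(\xi)\,\xi(\mu_i).
\]

\emph{Step 1.} We claim that for generic $\xi$, every $\eta\in T_y^*$ annihilating $K_m\xi$, and every $X\in T_y$,
\begin{equation}\label{key}
\eta\big((\nabla_X\sigma)\xi\big)=\eta(X)\,c(\xi)+\xi(X)\,\partial_\eta c(\xi).
\end{equation}
Here $\partial_\eta$ is the directional derivative in the vector space $T_y^*$.

Fix $\xi$ and put $\tau=\sigma-\sum f_i(\xi)\tau_i$, with constant coefficients. This is a section of $K_m$, and $\tau\xi=0$ at $y$. Extend $\xi$ to a 1-form with $\nabla\xi=0$ at $y$. Since $d_m$ is locally constant, $K_m\xi$ is a subbundle of $T$ near $y$, and $\eta$ extends to a 1-form annihilating it. Differentiating $\eta(\tau\xi)=0$ at $y$ gives $\eta((\nabla_X\tau)\xi)=0$. Therefore
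\[
\eta\big((\nabla_X\sigma)\xi\big)=\sum_if_i\,\eta\big((X\odot\mu_i)\xi\big)
=\eta(X)\,c+\xi(X)\sum_if_i\,\eta(\mu_i).
\]
It remains to see that $\partial_\eta f_i=0$. Consider the quadratic functions $q=\sigma(\xi,\xi)$ and $q_i=\tau_i(\xi,\xi)$ on $T_y^*$. They satisfy $\der q=\sum f_i\,\der q_i$, so $\sum\der f_i\wedge\der q_i=0$. The $\der q_i$ are independent, so by Cartan's lemma each $\der f_i$ is a combination of them. Finally, $\partial_\eta q_i=2\eta(\tau_i\xi)=0$. This proves \eqref{key}.

\emph{Step 2.} We claim that $c$ is linear. Since $d_m<n$, there is a nonzero polynomial map $\xi\mapsto\eta(\xi)$ such that $\tau(\eta(\xi),\xi)=0$ for all $\tau\in K_m$. We may assume that its components have no common factor. By \eqref{key},
\[
c\cdot(\xi\wedge\eta)(X,Y)=\xi(X)\,\eta\big((\nabla_Y\sigma)\xi\big)-\xi(Y)\,\eta\big((\nabla_X\sigma)\xi\big)
\]
is a polynomial in $\xi$ for all $X$ and $Y$.

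Suppose that an irreducible polynomial $f$ divides the reduced denominator of $c$. Then $f$ divides all the components of $\xi\wedge\eta$, but it does not divide some component $\eta_j$ of $\eta$. For $\tau\in K_m$ we have
\[
\eta_j\,\tau(\xi,\xi)=\tau(\eta_j\xi-\xi_j\eta,\ \xi),
\]
so $f$ divides $\tau(\xi,\xi)$. As $n\geq3$, the nondegenerate form $\sigma_0(\xi,\xi)$ is irreducible, and hence proportional to $f$. Thus every $\tau\in K_m$ is proportional to $\sigma_0$, contrary to $\dim K_m\geq2$. So $c$ is a polynomial, that is, $c(\xi)=\xi(\mu)$ for some $\mu\in T_y$.

\emph{Step 3.} Now \eqref{key} says that $(\nabla_X\sigma-X\odot\mu)\xi\in K_m\xi$ for generic $\xi$. Since $K_m$ is reflexive, $\nabla_X\sigma-X\odot\mu\in K_m$ for every $X$. Thus $\sigma\in K_{m+1}$, and the induction is complete.

If $d_{m+1}=d_m$, then $K_{m+1}\xi=K_m\xi$ for generic $\xi$. Reflexivity of $K_{m+1}$ then gives $K_m\subset K_{m+1}$.
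\end{proof}

\subsection{The curvature of the stable bundle}
We next examine the connection \eqref{tilde}.

\begin{proposition}\label{flat}
Let $m<n$. Suppose that $K=K_m=K_{m+1}$ near $x$, and that $K(x)$ contains a nondegenerate tensor.
\begin{enumerate}
\item If $d_m\leq n-2$, then $\tilde R=0$, and so $K(x)\subset\cS(x)$.
\item If $m=1$ and $d_1=n-1$, then $\ker\tilde R$ is a parallel subbundle of $K$, and so $\ker\tilde R(x)\subset\cS(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a section $\sigma$ of $K$, formula \eqref{tilde} gives
\[
\tilde R(X,Y)\sigma=R(X,Y)\cdot\sigma+X\odot\nu'Y-Y\odot\nu'X,
\qquad \nu'Y=\nabla_Y(\mu(\sigma))-\mu(\tilde\nabla_Y\sigma).
\]
In view of \eqref{first2}, $\tilde R\sigma$ belongs to the space $\mathcal N$ of those 2-forms $\Psi=\theta\odot\nu$ which take values in $K$. We study $\mathcal N$ at a point near $x$, where $K$ contains a nondegenerate $\sigma_0$. Note that adding a multiple of the identity to $\nu$ does not change $\Psi$.

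Let $\Psi=\theta\odot\nu\in\mathcal N$, and let $N:T^*\to T^*$ be the transpose of $\nu$. Take a generic $\xi$ and a nonzero $\eta$ annihilating $K\xi$. The equation $\eta(\Psi(X,Y)\xi)=0$ reads
\begin{equation}\label{N}
\eta\wedge N\xi+\xi\wedge N\eta=0 .
\end{equation}
Since $\sigma_0(\xi,\xi)\neq0$, the annihilator of $K\xi$ does not contain $\xi$. So $\xi$ and $\eta$ are independent, and \eqref{N} gives $N\xi\in\Span(\xi,\eta)$.

If $d_m\leq n-2$, there are two choices of $\eta$ which are independent modulo $\xi$. Then $N\xi$ is proportional to $\xi$ for generic $\xi$, so $N$ is scalar and $\Psi=0$. This proves (1).

Now let $d_m=n-1$ and $\Psi\neq0$. For generic $\xi$ we have $N\xi=a\xi+b\eta$ with $b\neq0$, and \eqref{N} gives $N\eta=a\eta+b'\xi$. Hence $(N-a)^2\xi=bb'\xi$. The minimal polynomial of a generic vector is the minimal polynomial of $N$, so $a$ does not depend on $\xi$. Subtracting $a$ from $N$, we get $N\xi=b\eta$. Thus the bilinear form $\sigma_0(N\cdot,\cdot)$ is skew, and $N$ has rank at least two. This has two consequences.

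First, $\dim\mathcal N\leq1$. Indeed, two maps $N$ and $N'$ normalised in this way satisfy $N\xi\wedge N'\xi=0$ for all $\xi$, and two such maps of rank at least two are proportional.

Second, $\alpha\wedge\Psi\neq0$ for every nonzero 1-form $\alpha$. Otherwise $X\odot\nu Y=Y\odot\nu X$ for all $X,Y\in\ker\alpha$. By unique factorisation, $\nu$ then acts on $\ker\alpha$ as a scalar $\kappa$, so $N-\kappa$ has rank at most one. The symmetric part of $\sigma_0((N-\kappa)\cdot,\cdot)$ is $-\kappa\sigma_0$, and it has rank at most two. As $n\geq3$, this forces $\kappa=0$, which contradicts the bound on the rank of $N$.

So in case (2) the constant rank of $\tilde R$ is zero or one. If it is zero, we are done. If it is one, then $\tilde R\sigma=\ell(\sigma)\Psi$ with nowhere vanishing $\ell\in K^*$ and $\Psi\in\mathcal N$. For a section $\sigma$ of $\ker\ell$, the Bianchi identity of $\tilde\nabla$ gives $\ell(\tilde\nabla\sigma)\wedge\Psi=0$. Hence $\ell(\tilde\nabla\sigma)=0$. Thus $\ker\ell=\ker\tilde R$ is parallel, and the connection induced on it is flat.
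\end{proof}

\subsection{The order of the last obstruction}
We obtain a statement slightly more precise than Theorem \ref{main}.

\begin{proposition}\label{precise}
Let $x$ be a regular point with $W(x)\neq0$, and put $k=d_1+1\leq n$. If $\cJ_k(x)$ contains a nondegenerate tensor, then $\cJ_k(x)=\cS(x)$.
\end{proposition}

\begin{proof}
By Lemma \ref{approx}, $K_k(x)$ contains a nondegenerate tensor. Therefore
\[
k-1=d_1\geq d_2\geq\dots\geq d_k\geq1 .
\]
Let $m<k$ be the first index with $d_m=d_{m+1}$. By Proposition \ref{reflexive}, $K_m=K_{m+1}$ near $x$. If $d_m\leq n-2$, then Proposition \ref{flat}(1) gives $\cJ_k(x)\subset K_m(x)\subset\cS(x)$.

Otherwise $m=1$, $d_1=n-1$ and $k=n\geq3$. Let $\sigma$ satisfy \eqref{metk}. By Lemma \ref{approx} it is congruent mod $\mm^3$ to a section $\sigma_1$ of $K_1$, and so $\D\sigma_1\equiv\theta\odot\mu\bmod\mm^2$. The sum of $T^*\otimes K_1$ and $\theta\odot T$ is direct, hence $\tilde\nabla\sigma_1\equiv0\bmod\mm^2$. It follows that $\tilde R\sigma_1=0$ at $x$. By Proposition \ref{flat}(2), $\sigma(x)\in\cS(x)$.
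\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $W$ vanishes near $x$, the structure is flat there, and $\cS(x)=\cJ_n(x)=S^2T_x$. Otherwise $\cS(x)\subset\cJ_n(x)\subset\cJ_{d_1+1}(x)$, and the theorem follows from Proposition \ref{precise}, Lemma \ref{jets} and Theorem \ref{liouville}.
\end{proof}

\section{When is the Weyl tensor enough?}\label{sec3}

We now show that the necessary condition \eqref{first} is usually sufficient. The argument uses the Bianchi identity. For the corresponding idea in the affine problem, where the connection itself is required to be metric, see Edgar \cite{edg}.

Consider the following linear equation for $\Phi\in T^*\otimes S^2T$:
\begin{equation}\label{B}
\sum_{\text{cyclic in }X,Y,Z}\xi\big(W(X,Y)\,\Phi(Z)\xi\big)=0
\qquad\text{for all }\xi\text{ and all }X,Y,Z\in\ker\xi .
\end{equation}
It is solved by all elements of $T^*\otimes K_1$ and, by the first Bianchi identity, by all elements of $\theta\odot T$.

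\begin{definition}
A Weyl tensor is \emph{rigid} if the space of solutions of \eqref{B} has dimension at most $2n$.
\end{definition}

This is a Zariski open condition on the value of $W$ at one point.

\begin{theorem}\label{generic}
\begin{enumerate}
\item Suppose that $W(x)$ is rigid. Then $[\nabla]$ is metrisable near $x$ if and only if the algebraic equation \eqref{first} has a nondegenerate solution at each point near $x$.
\item Let $n\geq5$, and fix a scalar product of any signature on $\bbR^n$. The algebraic curvature tensors of this scalar product whose projective Weyl part is rigid form a nonempty Zariski open set.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
Necessity follows by applying $\D$ to \eqref{met}. Conversely, near $x$ the tensor $W$ is rigid, and in particular nonzero. By Lemma \ref{basic} and the dimension bound, $K_1$ is a line bundle, and every solution of \eqref{B} lies in $(T^*\otimes K_1)\oplus(\theta\odot T)$.

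Let $\sigma$ be a nondegenerate section of $K_1$, and put $\Phi=\D\sigma$. By \eqref{first2} and \eqref{ricci}, $\D\Phi=\theta\odot\nu$ and $\Omega\cdot\Phi=-\theta\odot\D\nu$. The last equation implies \eqref{B}. Hence
\[
\D\sigma=\alpha\,\sigma+\theta\odot\mu
\]
with a 1-form $\alpha$ and a vector field $\mu$. Applying $\D$ once more, we see that $\der\alpha\,\sigma$ has the form $\theta\odot\chi$. So $\sigma(\xi,\xi)\,\xi\wedge\der\alpha=0$ for all $\xi$, and thus $\der\alpha=0$. If $\alpha=\der\phi$, then $e^{-\phi}\sigma$ solves \eqref{met}.
\end{proof}

\begin{proof}[Proof of (2)]
Real tensors are Zariski dense among the complex ones. So it suffices to find one complex curvature tensor, for the scalar product $\delta_{ab}$, whose Weyl part is rigid. In this proof there is no summation convention.

Write $S^{ab}=-S^{ba}$ for the curvature 2-forms, and $\Phi^{ab}=\sum_c\Phi^{ab}_c\theta^c$. By \eqref{curv} and \eqref{koszul}, equation \eqref{B} says that
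\[
(S\cdot\Phi)^{ab}=\sum_c\big(S^{ac}\wedge\Phi^{cb}+S^{bc}\wedge\Phi^{ca}\big)
\]
has the form $\theta\odot\chi$. The $2n$-dimensional space of tensors $\alpha\,\delta+\theta\odot\mu$ solves this for every $S$. We call these solutions trivial. Any $\psi=\theta\odot\chi$ satisfies, whenever different letters denote different indices,
\begin{align}
&\psi^{aa}_{ijl}=0,\label{t1}\\
&\psi^{ai}_{ajl}-\tfrac12\psi^{ii}_{ijl}=0,\label{t2}\\
&\psi^{ab}_{abl}+\psi^{bc}_{bcl}+\psi^{ca}_{cal}=0.\label{t3}
\end{align}

We take $S=S_0+\varepsilon S_1$, with
\[
S_0^{ab}=k_{ab}\,\theta^a\wedge\theta^b,\qquad
S_1^{ab}=\tfrac12\sum_{c,d}s_{abcd}\,\theta^c\wedge\theta^d .
\]
Here $k_{ab}=k_{ba}$, and $s$ is a curvature tensor whose components vanish unless all four indices are different. Its components on a set $\{a,i,j,l\}$ are determined by the triple
\[
s_a=(s_{aijl},\,s_{ajli},\,s_{alij}).
\]
This is an arbitrary triple with zero sum, and different four-element sets give independent triples. We choose $(k,s)$ generic, in the sense that it satisfies the finitely many nonempty Zariski open conditions which appear below.

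Suppose that there is a nontrivial solution $\Phi_\varepsilon$ for every $\varepsilon\neq0$. Take it of unit length in a fixed complement of the trivial solutions, and let $\Phi$ be a limit point as $\varepsilon\to0$. Since images of linear maps are closed, we obtain a nontrivial $\Phi$ and some $\Phi'$ such that both
\[
\psi_0=S_0\cdot\Phi\qquad\text{and}\qquad\psi_1=S_1\cdot\Phi+S_0\cdot\Phi'
\]
have the form $\theta\odot\chi$. We derive a contradiction in four steps.

\emph{Step 1.} Equation \eqref{t2} for $\psi_0$ is
\[
(k_{aj}-k_{ij})\Phi^{ij}_l-(k_{al}-k_{il})\Phi^{il}_j=0 .
\]
Together with its cyclic permutations in $i,j,l$, it forms a system $M_au=0$ for $u=(\Phi^{jl}_i,\Phi^{li}_j,\Phi^{ij}_l)$. Up to sign, $\det M_a$ equals
\[
(k_{aj}-k_{ij})(k_{al}-k_{jl})(k_{ai}-k_{il})-(k_{al}-k_{il})(k_{ai}-k_{ij})(k_{aj}-k_{jl}).
\]
This polynomial is nonzero, as the coefficient of $k_{ai}k_{aj}$ is $k_{il}-k_{jl}$. Hence $\Phi^{ij}_l=0$ for distinct $i,j,l$.

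\emph{Step 2.} Fix $a$, and put $q_l=\Phi^{la}_l$ for $l\neq a$. The term $S_0\cdot\Phi'$ does not contribute to equation \eqref{t1} for $\psi_1$, which becomes
\[
s_{aijl}\,q_i+s_{ajli}\,q_j+s_{alij}\,q_l=0 .
\]
On any four indices different from $a$, one can choose $s$ so that three of these equations read $q_i=q_j$, $q_j=q_l$ and $q_l=q_h$. So for generic $s$ they have only constant solutions. Since $n\geq5$, it follows that $q_l$ does not depend on $l$. Subtracting a trivial solution $\theta\odot\mu$, we achieve $\Phi^{ab}=0$ for all $a\neq b$.

\emph{Step 3.} Fix $l$, and put $p_a=\Phi^{aa}_l$ for $a\neq l$. Equation \eqref{t3} for $\psi_0$ is
\[
k_{ab}(p_b-p_a)+k_{bc}(p_c-p_b)+k_{ca}(p_a-p_c)=0 .
\]
On four indices, say $1,2,3,4$, these equations have only constant solutions when $k_{12}=k_{23}=k_{34}=1$ and $k_{13}=k_{14}=k_{24}=0$. The same is then true for generic $k$, so $p_a$ does not depend on $a$. Subtracting a trivial solution $\alpha\,\delta$, we achieve $\Phi^{aa}=r_a\theta^a$ with some numbers $r_a$.

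\emph{Step 4.} Now $(S_1\cdot\Phi)^{ab}=S_1^{ab}\wedge(r_b\theta^b-r_a\theta^a)$. Equation \eqref{t2} for $\psi_1$ and its cyclic permutations give $M_au'=r_as_a$, where $u'$ is formed from $\Phi'$ as in Step 1. Since $n\geq5$, there is a second index $b\notin\{a,i,j,l\}$, and
\[
r_aM_a^{-1}s_a=u'=r_bM_b^{-1}s_b .
\]
The triples $s_a$ and $s_b$ range independently over a plane. So for generic $s$ the vectors $M_a^{-1}s_a$ and $M_b^{-1}s_b$ are linearly independent. Hence $r_a=0$ for every $a$, and the original $\Phi$ was trivial. This is the required contradiction.
\end{proof}

\begin{remark}
For $n=4$ no Weyl tensor is rigid, since \eqref{B} then amounts to $20$ equations for $40$ unknowns. However, a generic curvature tensor has $d_1=1$. To see this, note that for $s_{4123}=s_{4231}=1$ and $s_{4312}=-2$ condition \eqref{first} confines $\sigma\xi$ to a line when $\xi$ is close to $\theta^4$. So by Proposition \ref{precise}, order two is generically enough in dimension four. We have not decided whether order one is generically enough there.
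\end{remark}

\section{A check list of bounded length}

The results of Section \ref{sec2} give the following procedure near a regular point $x$, for any $n\geq3$. The decision requires only differentiation and linear algebra.

\begin{enumerate}
\item Compute $W$. If it vanishes near $x$, the structure is flat, and hence metrisable.
\item Otherwise solve \eqref{first} for $K_1$. Then compute $K_2,K_3,\dots$ from \eqref{Km}.
\item Stop as soon as either $K_{m+1}(x)$ consists of degenerate tensors, or $K_{m+1}=K_m$. This happens for some $m\leq n-1$. In the first case the structure is not metrisable near $x$.
\item In the second case put $K=K_m$. If $m=1$ and $d_1=n-1$, replace $K$ by the kernel of the curvature of \eqref{tilde}.
\item The structure is metrisable near $x$ if and only if $K(x)$ contains a nondegenerate tensor.
\item To find all the metrics, extend the nondegenerate elements of $K(x)$ to sections $\sigma$ parallel for the flat connection \eqref{tilde}, and put $\hat g=|\det\sigma|^{-1}\sigma^{-1}$.
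\end{enumerate}

If $W(x)$ is rigid, then by Theorem \ref{generic} the decision can be made as soon as $K_1$ is known.

\section{Examples in all dimensions}

Our examples are nonmetric modifications of the metrics of conullity two introduced by Sekigawa \cite{sek} and by Kowalski, Tricerri and Vanhecke \cite{ktv}.

Put $m=n-1$, and use coordinates $(t,z^1,\dots,z^m)$. Let $\vartheta(t)\in(\bbR^m)^*$ and $v(t)\in\bbR^m$ be smooth curves, and put $f=\exp(\vartheta_iz^i)$. Take the coframe $\theta^0=f\,\der t$, $\theta^i=\der z^i$, with dual frame $(e_0,e_i)$. Define $\nabla$ by the connection 1-forms
\begin{equation}\label{ex}
\Gamma=J\,\theta^0,\qquad J=\begin{pmatrix}0&\vartheta_j\\-v^i&0\end{pmatrix}.
\end{equation}
Since $\der\theta^0=\vartheta_i\theta^i\wedge\theta^0$, this connection is torsionless. It is special, because $J$ is traceless, and its curvature is
\[
\Omega=J\,\vartheta_i\theta^i\wedge\theta^0 .
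\]
In the coordinates $(t,z)$, the curve $v$ enters only through the coefficients $\Gamma^i_{~tt}=-f^2v^i$. If $v=h\vartheta$ for a constant nondegenerate symmetric matrix $h$, then $\nabla$ is the Levi-Civita connection of
\begin{equation}\label{gh}
g_h=f^2\der t^2+(h^{-1})_{ij}\,\der z^i\der z^j .
\end{equation}

\begin{lemma}\label{exlemma}
Let $I$ be an interval on which $\vartheta$ does not vanish and spans $(\bbR^m)^*$, and let $B\subset\bbR^m$ be a ball. Every solution $\sigma$ of \eqref{met} on $I\times B$ has constant components in the frame $(e_0,e_i)$, and
\[
\sigma^{0i}=0,\qquad \sigma^{ij}\vartheta_j(t)=\sigma^{00}v^i(t).
\]
\end{lemma}

\begin{proof}
A solution satisfies \eqref{first2}. For generic $\xi$ we have $\xi\wedge\vartheta_i\theta^i\wedge\theta^0\neq0$, so \eqref{koszul} gives $J\cdot\sigma=0$. Hence $\D\sigma$ is the ordinary differential of the components of $\sigma$.

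The matrix $J$ is constant along every $X\in\Span(e_1,\dots,e_m)$. Differentiating $J\cdot\sigma=0$ along such an $X$ gives
\[
JX\odot\mu+X\odot J\mu=0 .
\]
Suppose that $\mu\neq0$ at some point. By unique factorisation, $JX=\vartheta(X)e_0$ is proportional to $X$ whenever $X$ is not proportional to $\mu$. Since $m\geq2$, this forces $\vartheta=0$, which is excluded. So $\mu=0$, and the components of $\sigma$ are constant. The stated relations follow from the $00$ and $0i$ components of $J\cdot\sigma=0$.
\end{proof}

\noindent{\bf Example 1.}
Let $\vartheta(t)=(1,t,\dots,t^{m-1})$, and define $w(u)\in\bbR^m$ by $\vartheta_i(t)w^i(u)=(t-u)^{m-1}$. Given a nondegenerate symmetric matrix $h_0$, put
\[
h(t)=h_0+\int_0^tw(u)\otimes w(u)\,\der u,\qquad v(t)=h(t)\vartheta(t).
\]
We restrict $t$ to an interval around $0$ on which $h(t)$ is nondegenerate. For each $t_0$ in this interval,
\begin{equation}\label{err}
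v(t)-h(t_0)\vartheta(t)=\int_{t_0}^t(t-u)^{m-1}w(u)\,\der u .
\end{equation}

Differentiating \eqref{err} $m$ times gives $v^{(m)}=(m-1)!\,w\neq0$, whereas $\vartheta^{(m)}=0$. So in Lemma \ref{exlemma} we must have $\sigma^{00}=0$, and then $\sigma=0$. The structure is therefore not metrisable near any point.

Now fix a point $x=(t_0,z_0)$, and compare $\nabla$ with the Levi-Civita connection $\hat\nabla$ of $g_{h(t_0)}$. Only the coefficients $\Gamma^i_{~tt}$ differ. By \eqref{err} there is a constant vector $b$ with
\[
\Gamma^i_{~tt}-\hat\Gamma^i_{~tt}\equiv b^i(t-t_0)^m\mod\mm^{m+1}.
\]
Consider the diffeomorphism
\[
F(t,z)=\Big(t,\ z+\frac{(t-t_0)^{m+2}}{(m+1)(m+2)}\,b\Big).
\]
Its Jacobian matrix is the identity mod $\mm^{m+1}$. So, mod $\mm^{m+1}$, the coefficients of $F^*\hat\nabla$ are those of $\hat\nabla$ plus the second derivatives of $F$. Thus the Levi-Civita connection of $F^*g_{h(t_0)}$ has the same $m$-jet at $x$ as $\nabla$. Every signature is obtained by choosing $h_0$ and the overall sign of the metric. We have shown that the order in Theorem \ref{main} cannot be lowered:

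\begin{proposition}\label{sharp}
For every $n\geq3$ and every signature, there is a real analytic projective structure on an open subset of $\bbR^n$ which is $(n-1)$-metrisable at each point, by a metric of that signature, but is not metrisable near any point.
\end{proposition}

\noindent{\bf Example 2.}
It was pointed out in \cite{bde} that, in the smooth category, local metrics need not fit together. A similar effect occurs at nonregular points. Take two different nondegenerate symmetric matrices $h_+$ and $h_-$, and put
\[
\vartheta(t)=e^{-1/t^2}(1,t,\dots,t^{m-1}),\qquad v(t)=h_\pm\vartheta(t)\quad\text{for }\pm t\geq0 .
\]
The connection \eqref{ex} is smooth on $\bbR^n$. On each of the half-spaces $\pm t>0$ it is the Levi-Civita connection of a metric \eqref{gh}. On the hyperplane $t=0$ its coordinate coefficients vanish to infinite order.

By Lemma \ref{exlemma}, a solution of \eqref{met} near a point of this hyperplane has components $c_\pm\,\mathrm{diag}(1,h_\pm)$ on the two sides, with constants $c_\pm$. Continuity forces $c_+=c_-=0$. Hence the restriction to regular points in Theorem \ref{main} cannot be dropped, whatever order is allowed:

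\begin{proposition}\label{dense}
For every $n\geq3$ there is a smooth projective structure on $\bbR^n$ which is $k$-metrisable at every point for every $k$, but is not metrisable near the origin.
\end{proposition}

\end{document}
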